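\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}

\title{The singular sets of complete metrics with constant positive $Q$-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\Delta}
\newcommand{\p}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ao}{\mathring{A}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\dist}{\operatorname{dist}}
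\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\maketitle

\begin{abstract}
We determine all pairs $(M,\Sigma)$, with $M$ a closed Riemannian manifold of dimension $n\geq5$ and $\Sigma$ a non-empty closed subset, such that $M\setminus\Sigma$ carries a complete conformal metric with constant positive $Q$-curvature and non-negative scalar curvature. Apart from the once punctured sphere, the only condition on $\Sigma$ is the vanishing of a Bessel capacity of critical dimension $\frac{n-4}{2}$.
\end{abstract}

\tableofcontents

\section{Introduction}

The maximum principle of Gursky and Malchiodi \cite{GM} and the work of Hang and Yang \cite{HY1,HY2} have led to an existence theory for metrics of constant positive $Q$-curvature on closed manifolds of dimension at least five. This paper concerns the singular version of that problem: which closed sets can be sent to infinity by such a metric?

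We begin with what is known at second order, where one asks for a complete conformal metric of constant positive scalar curvature on $M\setminus\Sigma$. On the sphere, Schoen and Yau \cite{SY} showed that $\dim_{\mathcal H}\Sigma\leq\frac{n-2}2$ is necessary, and Schoen \cite{S} solved the problem for finite sets of at least two points. Smooth submanifolds were treated by Mazzeo and Pacard \cite{MP}; see also \cite{CD} for the critical dimension. Recently, Li and Zhang \cite{LZ} proved existence for every closed $\Sigma\subset\mathbb S^n$ with at least two points and $\dim_{\mathcal H}\Sigma<\frac{n-2}{2}$. Chen and Ma \cite{CM} treated finite sets of at least two points in any manifold of positive Yamabe constant, and a result for one point is announced in \cite{HJ}. For scalar flat metrics on domains of the sphere, Karakhanyan \cite{K} found an exact criterion in terms of a Bessel capacity.

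We turn to the fourth order problem. Let $(M,g)$ be smooth, closed and connected, of dimension $n\geq5$. Let $R$ be its scalar curvature, $J=\frac{R}{2(n-1)}$, $A$ the Schouten tensor and $\Ao$ the trace-free part of $A$. Throughout we write
$$a=\frac{n-4}{2},\qquad p=\frac{n+4}{n-4}=1+\frac4a .$$
The $Q$-curvature and the Paneitz operator are
\begin{equation}\label{Q}
Q=-\D J+\frac{n^2-4}{2n}J^2-2|\Ao|^2,\qquad
P\vp=\D^2\vp+\operatorname{div}\big((4A-(n-2)Jg)\nabla\vp\big)+aQ\vp .
\end{equation}
The metric $u^{2/a}g$ has $Q$-curvature $1/a$ exactly when
\begin{equation}\label{main}
Pu=u^p .
\end{equation}

Hyder and Sire \cite{HS} constructed complete solutions under the hypothesis
\begin{equation}\label{H}
R\geq0,\qquad Q\geq0,\qquad Q\not\equiv0,
\end{equation}
when $\Sigma$ is a connected smooth closed submanifold with $0<\dim\Sigma<a$. Isolated singularities have been produced on the sphere \cite{AWY}, and on other manifolds under non-degeneracy and Weyl vanishing assumptions \cite{ACD}. In the opposite direction, Ma and Qing \cite{MQ}, following Chang, Hang and Yang \cite{CHY}, proved that a complete conformal metric with non-negative scalar curvature and $Q$-curvature can exist only if $\dim_{\mathcal H}\Sigma\leq a$.

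We write $\Capa(\Sigma)=0$ if, in local charts, $\Sigma$ is a null set for the Bessel capacity $C_{\frac{n+4}{n-2},\frac{n-2}{2}}$. We prove the following characterization.

\begin{thm}\label{thm1}
Let $(M,g)$ be a closed connected manifold of dimension $n\geq5$, and let $\Sigma\subsetneq M$ be closed and non-empty. Then $M\setminus\Sigma$ carries a complete metric conformal to $g$, with constant positive $Q$-curvature and non-negative scalar curvature, if and only if the following three conditions hold:
\begin{itemize}
\item[i)] some smooth metric on $M$ conformal to $g$ satisfies \eqref{H};
\item[ii)] $\Capa(\Sigma)=0$;
\item[iii)] $\Sigma$ has at least two points, or $(M,g)$ is not conformally the round sphere.
\end{itemize}
\end{thm}

Sufficiency follows from a more precise analytic statement.

\begin{thm}\label{thm2}
Let $\Sigma$ be as above. Assume \eqref{H}, ii) and iii), and let $\ve>0$. Then there is a positive $u\in C^\infty(M\setminus\Sigma)$ with $\|u\|_{L^p(M)}<\ve$ which solves \eqref{main} on $M$ in the sense of distributions and tends to infinity at $\Sigma$. The metric $u^{2/a}g$ is complete and has positive scalar curvature.

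If $\Sigma$ is infinite, there are distinct points $y_1,y_2,\dots\in M\setminus\Sigma$ and non-degenerate intervals $I_1,I_2,\dots$ such that, for every choice of $t_i\in I_i$, one of these solutions satisfies $u(y_i)=t_i$ for all $i$.
\end{thm}

\begin{rem}
Condition ii) holds if $\mathcal H^a(\Sigma)<\infty$ and fails if $\dim_{\mathcal H}\Sigma>a$, see \cite[Section 5.1]{AH}. For a smooth submanifold it thus reads $\dim\Sigma\leq\frac{n-4}{2}$, so both endpoints excluded in \cite{HS} are covered. So are intersecting submanifolds, arbitrary countable closed sets and fractal sets of small dimension. The last part of Theorem \ref{thm2} is the sense in which our family of solutions is infinite dimensional; we do not claim a manifold structure for it.
\end{rem}

\begin{rem}
The sign of the scalar curvature cannot be dropped from the problem. The hyperbolic metric on a ball of $\mathbb S^n$ is complete and has constant positive $Q$-curvature.
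\end{rem}

Our solutions are close to a sum of infinite towers of bubbles, centered at countably many points of $\Sigma$. Balanced chains of bubbles go back to Schoen \cite{S}. Successive finite families of ends, controlled with the three-kernel inequality, are used in \cite{LZ}, and the link between completeness and Wolff potentials appears in \cite{K}. Here the sizes of the towers come from a discrete equilibrium problem for the Wolff potential, which is what reaches the exact threshold. All towers are then corrected at once by the Schauder--Tychonoff theorem, so no non-degeneracy of intermediate solutions is needed. The geometry of $M$ acts on the largest bubble of each tower. We analyze this action according to the order of conformal flatness at the center, as is done at second order in \cite{CM} (see also \cite{Br}). Its sign comes from the second variation of the total $Q$-curvature and, as in \cite{HY2}, from the Ricci tensor of the scalar flat blow-up of $M$. The proof of necessity builds on ideas from \cite{MQ,HY1,GM}.

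\section{Preliminaries}\label{sec-prelim}

Except in Section \ref{sec-nec} and in the proof of Theorem \ref{thm1}, we assume \eqref{H}. The constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $(M,g)$, unless a further dependence is indicated.

\subsection{The Green function}

By \cite{GM}, \eqref{H} implies that $R>0$, that $P$ is positive definite and that its Green function $G$ is positive. Moreover, if $\vp\not\equiv0$ is smooth and $P\vp\geq0$, then $\vp>0$ and $\vp^{2/a}g$ has positive scalar curvature. Near the diagonal $G$ is asymptotic to the fundamental solution of $\D^2$, so $G(x,y)\approx d(x,y)^{-2a}$. We also write $G$ for the operator $P^{-1}$.

For $x\in M$ and small $s>0$ set $b=b_{x,s}=s^a(s+d(x,\cdot))^{-2a}$. Direct integration gives, for $l\geq1$,
\begin{equation}\label{Gb}
G(b^p)\approx G(\one_{B(x,s)}b^p)\approx b,\qquad G(\one_{M\setminus B(x,ls)}b^p)\lesssim l^{-4}b .
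\end{equation}
For $f\geq0$ let $K(f)=\sup_MG(f^{p-1})$. The triangle inequality yields the three-kernel inequality $G(x,y)G(y,z)\lesssim G(x,z)(G(x,y)+G(y,z))$. Hence, for every positive measure $\nu$,
\begin{equation}\label{3G}
G(f^{p-1}G\nu)\lesssim K(f)\,G\nu .
\end{equation}

\subsection{Wolff potentials}

For a finite positive measure $\nu$ and $0\leq r<1$ we set
$$\WW_r^\nu(y)=\int_r^\infty\nu(B(y,t))^{1/a}\,\frac{dt}{t^2},\qquad\WW^\nu=\WW^\nu_0 .$$
By the dual definition of capacity and Wolff's inequality \cite[Sections 2.2 and 4.5]{AH}, \emph{$\Capa(\Sigma)=0$ if and only if $\int\WW^\nu d\nu=\infty$ for every non-zero $\nu$ supported in $\Sigma$.} In particular such a set has zero volume.

\begin{lem}\label{wolff}
\begin{itemize}
\item[i)] If $\WW^\nu=\infty$ on $\Sigma$, then $G\nu\to\infty$ at $\Sigma$, and every divergent curve in $M\setminus\Sigma$ has infinite length for $(G\nu)^{2/a}g$.
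\item[ii)] If $\WW^\nu(y)<\infty$, then $\int_M(G\nu)^{1/a}d(y,\cdot)^{1-n}<\infty$.
\item[iii)] If $r>0$ and $\WW_r^\nu\leq2$ on $M$, then $G_r\nu:=\int(r+d(\cdot,y))^{-2a}d\nu(y)$ satisfies $G_r\nu\lesssim r^{-a}$ and $K(G_r\nu)\lesssim1$.
\end{itemize}
\end{lem}

\begin{proof}
i) If $G\nu(y)<\infty$, then $t^{-2a}\nu(B(y,t))$ is bounded and $\WW^\nu(y)<\infty$. So $G\nu=\infty$ on $\Sigma$, and the first claim follows by lower semicontinuity. Since $\inf G\nu>0$, a divergent curve of finite length would converge to some $y\in\Sigma$. At distance $t$ from $y$ we have $(G\nu)^{1/a}\gtrsim\nu(B(y,t))^{1/a}t^{-2}$, so the length is infinite after all.

For ii) and iii), fix $y$, let $t,t'$ range over powers of $2$, and put $\theta(t)=t^{-a}\nu(B(y,t))$. Then $\sum_{t\geq r}\theta(t)^{1/a}\lesssim\WW_r^\nu(y)$. Let $\nu_t$ be the restriction of $\nu$ to $B(y,2t)$. On $B(y,t)$,
$$t^aG(\nu-\nu_t)\lesssim\tilde\theta(t):=\sum_{t'\geq t}(t/t')^a\theta(t'),$$
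and $\sum_{t\geq r}\tilde\theta(t)^q\leq C_q\sum_{t\geq r}\theta(t)^q$ for every $q>0$. Let $t\leq2\operatorname{diam}M$ and $\theta=\theta(2t)$. By the weak type estimate for Riesz potentials, the proportion of $B(y,t)$ on which $t^aG\nu_t>h$ is $\lesssim(\theta/h)^{n/(2a)}$. As $1/a<n/(2a)$, the mean of $(t^aG\nu_t)^{1/a}$ over $B(y,t)$ is $\lesssim\theta^{1/a}$. Summing over $t$ proves ii).

In iii) every ball of radius $t\geq r$ has mass $\lesssim t^a$, whence $G_r\nu\lesssim r^{-a}$. Let $q=p-1=4/a$. We must bound the sum over $t$ of the means of $(t^aG_r\nu)^q$ on $B(y,t)$. The terms $t<r$ and the contributions of $\nu-\nu_t$ have bounded sum by the above. With $\mathcal M$ the maximal function, Hedberg's argument gives
$$G_r\nu_t\lesssim\int_0^\infty\min\{\rho^n\mathcal M\nu_t,\rho^a\}\rho^{-2a-1}d\rho\lesssim(\mathcal M\nu_t)^{1/p}.$$
So the proportion of $B(y,t)$ on which $t^aG_r\nu_t>h$ is also $\lesssim\theta h^{-p}$. For $t\geq r$ we have $\theta\lesssim1$, and the mean of $(t^aG_r\nu_t)^q$ is at most a constant times
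$$\int_0^\infty h^{q-1}\min\{1,(\theta/h)^{n/(2a)},\theta h^{-p}\}\,dh .$$
Splitting at $h=\theta$ and $h=1/\theta$, this is $\lesssim\theta^{\min\{q,2\}}$, with an extra factor $\log(2+1/\theta)$ if $n=8$. Since $a\geq\frac12$, it is $\lesssim\theta^{1/a}$ in every case, and we can sum.
\end{proof}

\subsection{Adapted coordinates}

For $x\in M$ let $\ell=\ell(x)\in[2,n]$ be the largest integer in that interval such that some conformal metric equals $dy^2+O(|y|^\ell)$ in some chart centered at $x$. We may choose this metric in the form $g_x=\varpi^{2/a}g$, with $\varpi(x)=1$ and $\frac12\leq\varpi\leq2$ on $M$, in such a way that near $x$
$$g_x=\exp H,\qquad\operatorname{tr}H=0,\qquad H=h+O(|y|^{\ell+1}).$$
Here $H$ is smooth with compact support in $\R^n$, and $h$ is a homogeneous polynomial of degree $\ell$. A change of coordinates adds to $h$ the trace-free part of the Lie derivative of $dy^2$ along any homogeneous polynomial vector field of degree $\ell+1$. We may therefore take $h$ in a fixed complement $\mathsf H_\ell$ of the space of these tensors. By maximality, $h\neq0$ if $\ell<n$.

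A non-zero $h\in\mathsf H_\ell$ has non-zero linearized Weyl tensor $W'(h)$. Otherwise the Bianchi identity shows that its linearized Schouten tensor is a Hessian $\nabla^2f$. Then $h+2f\,dy^2$ has zero linearized curvature, so it is a Lie derivative of $dy^2$, which is excluded.

The equation is conformally covariant: on passing from $g_x$ to $g$, solutions are multiplied by $\varpi$ and right-hand sides by $\varpi^p$. We define objects attached to $x$ using $g_x$, and transfer them to $g$ by this rule without changing notation. The bounds on $\varpi$ keep all comparison constants independent of $x$.

\subsection{Bubbles}

Let $\Lambda\geq1$ be a constant, to be fixed in Proposition \ref{force} in terms of $n$ only. For $s>0$ and $\zeta\in\R^n$ with $|\zeta|\leq\Lambda$, set
$$\UU(y)=\UU_{s,\zeta}(y)=\alpha_n\Big(s-2\zeta\cdot y+\frac{1+|\zeta|^2}{s}|y|^2\Big)^{-a},$$
where $\alpha_n$ is chosen so that $\D^2\UU=\UU^p$. This is the standard bubble of scale $t=s/(1+|\zeta|^2)$ and center $t\zeta$. We write
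$$\p=(\p_0,\dots,\p_n)=(s\p_s,\nabla_\zeta),\qquad\mm(\zeta)=\p\log t^a=\Big(a,\frac{-2a\zeta}{1+|\zeta|^2}\Big).$$
Then
\begin{equation}\label{dlog}
\p\log\UU=\mm+O\Big(\frac{s}{s+|y|}\Big),\qquad\p\log\UU=-(a,0)+O\Big(\frac{|y|}{s}\Big).
\end{equation}
We fix functions $Y_k=s^{-a-4}Y_k^\zeta(y/s)$, $0\leq k\leq n$, smooth in all variables and supported in $\{s<|y|<2s\}$, such that $\int Y_k\p_l\UU=\delta_{kl}$.

Let $\chi$ be a cut-off function equal to $1$ near $x$, supported in a small ball on which $g_x=\exp H$ and $|y|\approx d(x,y)$. We put
$$V=\chi\UU,\qquad U=G(V^p),\qquad Z=\p U,\qquad\|\vp\|=\sup_M|\vp|/b_{x,s}.$$
From now on ``$s$ small'' refers to a threshold which may depend on $x$. Likewise $o(1)$ refers to $s\to0$ with $x$ fixed, uniformly in $\zeta$. \emph{No uniformity of these thresholds in $x$ will be needed.}

By \eqref{Gb}, $U\approx b$ and $|Z|\lesssim b$. Given $\delta>0$, the asymptotics of $G$ and \eqref{Gb} show that, for $s$ small,
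\begin{equation}\label{UU}
|U-\UU|+|Z-\p\UU|\leq\delta b\quad\text{on a ball around $x$ independent of $s$.}
\end{equation}
Outside this ball $Z/U\to\mm$, because $V^p$ concentrates at $x$ and $\int\UU^p$ is a constant multiple of $t^a$. With \eqref{dlog} we get
\begin{equation}\label{ZU}
Z/U=\mm+O(\delta)\ \text{ off }B(x,s/\delta),\qquad Z/U=-(a,0)+O(\delta)\ \text{ on }B(x,\delta s).
\end{equation}
Also, by \eqref{Gb} and \eqref{UU},
\begin{equation}\label{small}
\big\|G|f|\big\|=o(1)\quad\text{for }f=U^p-V^p,\quad(U^{p-1}-V^{p-1})b,\quad pU^{p-1}Z-\p(V^p).
\end{equation}

\section{Linearized operator around a bubble}\label{sec-lin}

\begin{lem}\label{linear}
For $s$ small, $\psi\in L^\infty(M)$ and $\beta\in\R^{n+1}$, the problem
$$\vp=G(pV^{p-1}\vp+c\cdot Y)+\psi,\qquad\int\vp Y=\beta$$
has a unique solution $(\vp,c)\in L^\infty(M)\times\R^{n+1}$, and $\|\vp\|+|c|\lesssim\|\psi\|+|\beta|$.
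\end{lem}

\begin{proof}
Consider first the same problem on $\R^n$, with $s=1$. The operator $\vp\mapsto\D^{-2}(p\,\UU^{p-1}\vp)$ is compact for the norm $\sup|\vp|/\UU$, and its fixed points are spanned by the $\p_k\UU$. This follows by stereographic projection, since the Paneitz operator of $\mathbb S^n$ acts on harmonics of degree $j$ by $\Gamma(j+\frac n2+2)/\Gamma(j+\frac n2-2)$. For zero data, testing with $\p\UU$ gives $c=0$, and then $\vp=0$. So the lemma holds on $\R^n$, uniformly for $|\zeta|\leq\Lambda$.

On $M$ the Fredholm alternative reduces the lemma to the estimate. Take a sequence $s\to0$ of solutions with $\|\vp\|+|c|=1$ and $\|\psi\|+|\beta|\leq\ve$, and rescale by $\vp\mapsto s^a\vp(s\,\cdot)$. Along a subsequence, $\vp-\psi$ converges locally uniformly and $\psi$ converges weakly-$*$. By \eqref{Gb} the limit solves the Euclidean problem with data of size $O(\ve)$. Hence, for each $l$, we eventually have $|c|\lesssim\ve$ and $|\vp|\lesssim\ve b$ on $B(x,ls)$. The equation and \eqref{Gb} now give $1\lesssim\ve+l^{-4}$. Thus $\ve\gtrsim1$, with a constant independent of $x$.
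\end{proof}

\begin{prop}\label{one}
Let $\delta>0$ be small, and then $s$ small. If $|f|\leq\delta b^p$, the problem
$$Pu=u^p+f+c\cdot Y,\qquad\int(u-V)Y=0$$
has a unique solution $(u[f],c[f])$ with $\|u-U\|$ small. It satisfies $\|u[f]-U\|\lesssim\delta$, $\|u[0]-U\|=o(1)$ and
\begin{equation}\label{cf}
c[f]=c[0]-\int fZ+O\Big(\delta\int|f|U\Big).
\end{equation}
As a map into $C^0(M)\times\R^{n+1}$ it is continuous in $(s,\zeta,f)$, with the $L^1$ topology on $f$.
\end{prop}

\begin{proof}
The function $\vp=u-U$ has to solve the problem of Lemma \ref{linear} with $\beta=\int(V-U)Y=o(1)$ and
$$\psi=G\big((U+\vp)^p-V^p-pV^{p-1}\vp+f\big).$$
By \eqref{small}, $\|\psi\|\lesssim\delta+o(1)$ at $\vp=0$. On a small ball $\|\vp\|\leq\delta_0$, the map $\vp\mapsto\psi$ has Lipschitz constant $O(\delta_0)+o(1)$. The contraction principle gives everything except \eqref{cf}.

The difference $\phi=u[f]-u[0]$ satisfies $\int\phi Y=0$ and
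$$(P-q)\phi=f+(c[f]-c[0])\cdot Y,\qquad q=pU^{p-1}(1+O(\delta)).$$
By \eqref{small} and a Neumann series, Lemma \ref{linear} holds with $q$ in place of $pV^{p-1}$. So there are functions $\tilde Z_k$ with $(P-q)\tilde Z_k\in\operatorname{span}\{Y_l\}$ and $\int\tilde Z_kY_l=\delta_{kl}$. Since $Z=G(\p(V^p))$, the same lemma and \eqref{small} give $\|\tilde Z-Z\|\lesssim\delta$. Testing the equation of $\phi$ with $\tilde Z$ gives $c[f]-c[0]=-\int f\tilde Z$.
\end{proof}

\section{The multipliers of a single bubble}\label{sec-force}

The vector $-c[0]$ can be viewed as the force which the geometry of $M$ exerts on a bubble. We split vectors of $\R^{n+1}$ as $X=(X_0,X')\in\R\times\R^n$.

If $M$ is conformally the round sphere, we use stereographic charts. Then $\UU$ extends to an exact solution of \eqref{main}, and $c[0]=0$ by uniqueness. In this case we set $\omega=0$, $X=0$ and $\Lambda_x=1$ in the notation below.

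\begin{prop}\label{force}
There is $\Lambda=\Lambda(n)$ with the following property. Suppose that $M$ is not conformally the round sphere, and let $x\in M$. Then there are $\Lambda_x\in[1,\Lambda]$ and functions $X(\zeta)$, $\omega(s)$ such that, for $|\zeta|\leq\Lambda_x$,
$$-c[0]=\omega(s)\big(X(\zeta)+o(1)\big),\qquad X_0\geq\Lambda^{-1},\qquad|X|\leq\Lambda,$$
and
\begin{equation}\label{LS}
\dist\big(X'(\zeta),[0,\infty)\zeta\big)\geq\Lambda^{-1}\quad\text{for }|\zeta|=\Lambda_x .
\end{equation}
Moreover $\omega(s)\to0$ as $s\to0$. For $s$ small, $\omega(s)\geq s^{5a/2}$ and $\omega(s)/\sqrt s$ is increasing.
\end{prop}

\begin{proof}
The expansions below hold on any bounded set of $\zeta$, with constants that may depend on $x$. We work with $g_x$. Let
$$I(\vp)=\frac12\int\vp P\vp-\frac1{p+1}\int|\vp|^{p+1},\qquad e=PV-V^p,$$
and let $I_0$ be the Euclidean value of $I(\UU)$. Put
$$\omega_0=s^{2\ell}\ \text{ if }\ell<a,\qquad\omega_0=s^{2a}\log\tfrac1s\ \text{ if }\ell=a,\qquad\omega_0=s^{2a}\ \text{ if }\ell>a .$$

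\step{Step 1} \emph{Size of the error.}
On $\R^n$ set
$$[\vp]=\sum_{j=0}^2|y|^{j-2}|\nabla^j\vp|,\qquad\NN(\vp)^2=\int\min\{|y|,1\}^{2\ell}[\vp]^2 .$$
Then $\NN(\UU)^2\approx\omega_0$, and $\|[\vp]\|_{L^2}\lesssim\|\D\vp\|_{L^2}$ by the Hardy--Rellich inequalities. The integrand of the bilinear form of $P_{\exp H}$ is the sum of three terms: $\D\vp\D\psi$, a term linear in $H$ of size $O(|y|^\ell[\vp][\psi])$, and a remainder $O(|y|^{2\ell}[\vp][\psi])$. For $\vp=\psi=\UU$ the linear term integrates to zero, by Lemma \ref{second}. Hence
\begin{equation}\label{EQ}
e=\mathcal E\UU+O(s^{a+4}),\qquad I(V)-I_0=\mathcal Q(\UU,\UU)+O(s^n),
\end{equation}
and these identities may be differentiated with $\p$. Here $\mathcal E\vp=P(\chi\vp)-\chi\D^2\vp$ and the symmetric form $\mathcal Q$ do not depend on $(s,\zeta)$, and
$$\|\mathcal E\vp\|_{H^{-2}}\lesssim\NN(\vp),\qquad|\mathcal Q(\vp,\psi)|\lesssim\NN(\vp)\NN(\psi).$$
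So $e$ and $\p e$ are $O(\sqrt{\omega_0})$ in $H^{-2}$, and $\p I(V)=O(\omega_0)$.

\step{Step 2} \emph{A formula for $c=c[0]$.}
Let $w=u[0]-V$ and $N=(V+w)^p-V^p-pV^{p-1}w$. Then
\begin{equation}\label{w}
Pw-pV^{p-1}w=-e+N+c\cdot Y,\qquad\int wY=0 .
\end{equation}
Testing with $\p V$ gives
\begin{equation}\label{c}
c=\p I(V)+\langle\p e,w\rangle-\int N\,\p V,\qquad|N\,\p V|\lesssim V^{p-1}w^2+|w|^{p+1}.
\end{equation}
Since $w\to0$ in $L^{p+1}$, both $\|N\|_{H^{-2}}$ and $\int N\,\p V$ are $o(\|w\|_{H^2})$.

We claim that $\|w\|_{H^2}\lesssim\sqrt{\omega_0}$. If not, by \eqref{w} and \eqref{c} the rescalings of $w/\|w\|_{H^2}$ converge weakly, along a sequence, to an element of $\ker(\D^2-p\,\UU^{p-1})$ orthogonal to $Y$. This limit is zero. The embedding $\dot H^2(\R^n)\subset L^2(\UU^{p-1}dy)$ is compact, so $\int V^{p-1}w^2=o(\|w\|_{H^2}^2)$. Testing \eqref{w} with $w$ now contradicts the positivity of $P$.

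It follows that $c=O(\omega_0)$. Along any sequence $s\to0$, after passing to a subsequence, $\zeta$ converges and the rescalings of $w/\sqrt{\omega_0}$ converge to some $w_1\in\dot H^2(\R^n)$. The convergence is weak, almost everywhere, and strong in $L^2(\UU^{p-1}dy)$.

\step{Step 3} \emph{The case $\ell<a$.}
For $\vp\in\dot H^2(\R^n)$, expand the integrand of $I(\UU+\ve\vp)$, computed in the metric $\exp(\ve h)$, in powers of $\ve$. As $\ell<a$, the coefficient of $\ve^2$ is integrable on $\R^n$. Its integral has the form
$$\mathcal B(\vp)=\mathcal Q_h(\UU,\UU)+\langle\mathcal E_h\UU,\vp\rangle+\frac12\int\big((\D\vp)^2-p\,\UU^{p-1}\vp^2\big),$$
where $\mathcal Q_h$ and $\mathcal E_h$ are the scaling limits of $s^{-2\ell}\mathcal Q$ and $s^{-\ell}\mathcal E$. By dominated convergence in \eqref{w} and \eqref{c}, $w_1$ is a critical point of $\mathcal B$ at $s=1$, and $c/\omega_0\to(\p\mathcal B)(w_1)$. Since $w_1$ is critical, this limit is the $\p$-derivative of the critical value of $\mathcal B$.

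By translation and dilation, the critical value for the bubble of center $\xi$ and scale $t$ is a fixed quadratic form evaluated at the polynomial $h(\xi+t\,\cdot)$. It is therefore a homogeneous polynomial of degree $2\ell$ in $(\xi,t)$. It is negative for $t>0$: apply Lemma \ref{second} to $h$ cut off at a large radius, let the radius tend to infinity, and recall that $W'(h)\neq0$. In our parameters the critical value is thus $-s^{2\ell}\Phi_h(\zeta)$, where $\Phi_h>0$ and $(1+|\zeta|^2)^{2\ell}\Phi_h$ is a polynomial of degree at most $2\ell$. We obtain the desired expansion with
$$\omega=|h|^2s^{2\ell},\qquad X=(2\ell\,\Phi,\nabla\Phi),\qquad\Phi=\Phi_{h/|h|}.$$

The semialgebraic set $\{\zeta:\nabla\Phi(\zeta)\in[0,\infty)\zeta\}$ is bounded. Otherwise, by the curve selection lemma \cite{Mi}, it would contain a curve along which $|\zeta|$ increases to infinity. Then $\Phi$ would be non-decreasing along this curve, whereas $\Phi$ is positive and tends to $0$. We choose $\Lambda_x\geq1$ beyond this set. The same radius works, with a uniform margin, for all nearby unit vectors of $\mathsf H_\ell$. By compactness of the unit spheres of the finitely many spaces $\mathsf H_\ell$, the constant $\Lambda$ can be chosen in terms of $n$ alone.

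\step{Step 4} \emph{The case $\ell\geq a$.}
Now the rescalings of $e/\sqrt{\omega_0}$ tend to zero on compact sets. So $w_1=0$, and \eqref{w} gives $w=-Ge+o(\sqrt{\omega_0})$ in $H^2$. The explicit formula for $\UU$ gives $[\p\UU-\mm\,\UU]\lesssim\frac{s}{s+|y|}[\UU]$, so $\NN(\p\UU-\mm\,\UU)=o(\sqrt{\omega_0})$. By \eqref{EQ},
$$\p e=\mm\,e+o(\sqrt{\omega_0}),\qquad\p I(V)=2(I(V)-I_0)\,\mm+o(\omega_0).$$
Define
\begin{equation}\label{F}
F(s,\zeta)=I(V)-I_0-\tfrac12\langle e,Ge\rangle .
\end{equation}
Then both $c$ and $\p F$ equal $2F\mm+o(\omega_0)$. Lemma \ref{sign} states that $\omega(s):=-F(s,0)\gtrsim\omega_0$. Integrating in $\zeta$ we get $F=-\omega\,((1+|\zeta|^2)^{-2a}+o(1))$, and the $s$-derivative gives $s\omega'/\omega\to2a\geq1$. The proposition follows with $X=2(1+|\zeta|^2)^{-2a}\mm(\zeta)$ and $\Lambda_x=1$.
\end{proof}

\section{Approximate solutions}\label{sec-approx}

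In this section and the next, $\Sigma$ satisfies ii) and iii) of Theorem \ref{thm1}.

\subsection{Choice of the centers}

We shall choose distinct points $x_i\in\Sigma$ and scales $\lambda_i>0$, grouped in successive finite generations. For $k\neq i$ we write $k\succ i$ if $k$ belongs to a later generation than $i$, and $k\preceq i$ otherwise. With $d_i=d(x_i,\cdot)$ we set
$$D_i=\min\{d_i^{-a},\lambda_i^ad_i^{-2a}\},\qquad S=\inf_i\sum_{k\neq i}D_k .$$

\begin{prop}\label{centers}
Let $\eta>0$, and let $s_0:\Sigma\to(0,\frac14]$ be any function. There is a finite or countable family $(x_i,\lambda_i)$ with $\lambda_i\leq s_0(x_i)$ and the following properties.
\begin{itemize}
\item[a)] $\sum_i\lambda_i^a\leq\eta$ and $K(S)\leq\eta$.
\item[b)] $\lambda_i\leq\eta\,d(x_i,x_k)$ for $k\preceq i$, and $\lambda_i^a\sum_{k\preceq i}D_k(x_i)\leq\eta$.
\item[c)] $\sum_{k\succ i}\int D_i^pD_k\leq\lambda_i^{4a}$.
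\item[d)] If $\Sigma$ is not a point, then for every $i$ there is $k\preceq i$ with $\lambda_k\geq\lambda_i$.
\item[e)] Let $s_{ij}\geq\lambda_i^{3j}$, $j\geq1$, satisfy $s_{i,j+1}\leq s_{ij}/2$. Let $c>0$, and let $\mu$ be a finite measure such that $\mu(B(x_i,t))\geq(ct)^a$ for all $i$ and all $t\in\{\lambda_i,s_{i1},s_{i2},\dots\}$. Then $\WW^\mu=\infty$ on $\Sigma$.
\end{itemize}
\end{prop}

\begin{proof}
The first generation consists of two points of $\Sigma$ (one, if $\Sigma$ is a point) with a common scale. We take it so small that a) and b) hold strictly. All later scales will be smaller, which gives d). We keep the inequalities in a)--c) strict at every finite stage.

Choose $\vartheta_m>0$ and positive integers $N_m$, $m\geq2$, such that $\sum\vartheta_m^4$ is sufficiently small, while $\sum_{m:N_m=N}\vartheta_m=\infty$ for every $N$. Set $r_1=\frac14$. Suppose that the generations before the $m$-th and a radius $r_{m-1}$ have been chosen. We call their points old, and put
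$$\Sigma_m=\{x\in\Sigma:\ s_0(x)\geq1/N_m,\ \ d(x,x_i)\geq\lambda_i^{3m}\text{ for all old }i\}.$$
If $\Sigma_m$ is empty, so is the generation, and $r_m=r_{m-1}$.

\step{Step 1} \emph{An equilibrium measure.}
For $r<r_{m-1}$ take a maximal $r$-separated set $\{x_i\}\subset\Sigma_m$, and consider $\nu=\sum\nu_i\delta_{x_i}$ with $\nu_i\in[0,1]$. By Brouwer's theorem, the map sending each $\nu_i$ to the point of $[0,1]$ nearest to $\nu_i+1-\WW^\nu_r(x_i)$ has a fixed point. As $\WW_r^\nu(x_i)\geq\nu_i^{1/a}/r$, no $\nu_i$ equals $1$ there. So
$$\WW_r^\nu(x_i)\geq1\ \text{ for all $i$, with equality if }\nu_i>0 .$$
In particular $\nu_i\leq r^a$. If $x_i$ is a point of $\operatorname{supp}\nu$ nearest to $y$, then $\nu(B(y,t))\leq\nu(B(x_i,2t))$. Hence $\WW_r^\nu\leq2$ on $M$, and the masses $\nu(M)$ are bounded. A weak limit as $r\to0$ is supported in $\Sigma$, and its Wolff potential is at most $2$ by Fatou's lemma. Since $\Capa(\Sigma)=0$, we conclude that $\nu(M)\to0$.

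The new generation consists of the $x_i$ with $\nu_i>0$, with scales $\lambda_i=\vartheta_m\nu_i^{1/a}\leq\vartheta_mr$. The radius $r=r_m$ will be taken small. In particular we require $r\leq1/N_m$ and $\nu(M)^{1/a}\leq r_{m-1}/2$.

\step{Step 2} \emph{Properties a)--c).}
As $r\to0$, the new points stay away from the old ones and $\sum_{\rm new}\lambda_i^a\to0$. This handles c), the first part of a), and the contribution of the old points to b). Among the new points, $\lambda_i\leq\vartheta_md(x_i,x_k)$, and Lemma \ref{wolff} iii) gives $\lambda_i^a\sum_{k\neq i}D_k(x_i)\lesssim\vartheta_m^{2a}$. So b) holds.

Let $S_{\rm old}$, $S_{\rm new}$ and $S_{\rm all}$ be the functions $S$ of the old family, of the new family and of their union. Every point of $M$ is at distance at least $r/2$ from all new centers but one. So $S_{\rm new}\lesssim\vartheta_m^aG_r\nu$, and $K(S_{\rm new})\lesssim\vartheta_m^4$ by Lemma \ref{wolff} iii). Moreover
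$$S_{\rm all}=S_{\rm new}+f,\qquad f=S_{\rm old}+\min\{\max_{\rm old}D_i,\max_{\rm new}D_i\},$$
and hence
$$S_{\rm all}^{p-1}\leq(2S_{\rm new})^{p-1}+(f+\min\{f,S_{\rm new}\})^{p-1}.$$
As $r\to0$ the last term stays uniformly bounded and converges in measure to $S_{\rm old}^{p-1}$, so its potential converges uniformly. Thus $K(S_{\rm all})\leq K(S_{\rm old})+C\vartheta_m^4$ for $r$ small, with $C$ independent of $m$. Property a) follows by monotone convergence.

\step{Step 3} \emph{Property e).}
Let $y\in\Sigma$. If $d(y,x_i)<\lambda_i^{3m}$ for some $i$, then each of the non-overlapping intervals $[2s_{ij},4s_{ij}]$, $j\leq m$, contributes at least $c/4$ to $\WW^\mu(y)$. If this happens for infinitely many $m$, we are done.

Otherwise fix $N\geq1/s_0(y)$. Then $y\in\Sigma_m$ for all large $m$ with $N_m=N$. Let $x$ be a point of the corresponding separated set with $d(x,y)<r_m$. The balls $B(x_i,\lambda_i)$ of generation $m$ are disjoint, so
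$$\mu(B(y,3t))\geq(c\vartheta_m)^a\nu(B(x,t))\quad\text{for }t\geq r_m .$$
Since $\WW^\nu_{r_m}(x)\geq1$ and $\WW^\nu_{r_{m-1}}(x)\leq\frac12$, the interval $[3r_m,3r_{m-1}]$ contributes at least $c\vartheta_m/6$ to $\WW^\mu(y)$. The sum over these $m$ diverges.
\end{proof}

We have $\sum D_i=\max D_i+S$ and $\int D_i^p\lesssim\lambda_i^a$. So a) gives
\begin{equation}\label{Lp}
\int\Big(\sum_iD_i\Big)^p\lesssim\sum_i\int(D_i^p+S^{p-1}D_i)\lesssim(1+K(S))\sum_i\lambda_i^a\lesssim\eta\qquad(\eta\leq1).
\end{equation}

\subsection{Towers of bubbles}

We fix constants $\kappa\gg\delta\gg\sigma\gg\eta>0$, each small in terms of $(M,g)$ and of the preceding ones. Implicit constants do not depend on them. For each $x\in\Sigma$ we choose $s_0(x)\leq\eta$ so small that:
\begin{itemize}
\item for $s\leq s_0(x)$ the results of Sections \ref{sec-prelim}--\ref{sec-force} apply, the $o(1)$ terms in their statements are at most $\delta$, and $\omega(s)\leq\eta$;
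\item on $\{|y|\leq s_0(x)\}$, \eqref{UU} holds and the coefficients of order $j$ of $P_{g_x}-\D^2$ are at most $|y|^{j-3}$.
\end{itemize}
The last condition can be met because $\ell\geq2$. We then apply Proposition \ref{centers}.

To each $\alpha=(i,j)$, $j\geq1$, we attach a bubble at $x_i$ with parameters $(s_\alpha,\zeta_\alpha)$, where
\begin{equation}\label{par}
s_{i1}\in[\kappa\lambda_i,\lambda_i],\qquad\varrho_{ij}:=\frac{s_{i,j+1}}{s_{ij}}\in[\lambda_i^3,\sigma],\qquad|\zeta_{ij}|\leq\Lambda_{x_i}.
\end{equation}
The associated objects are written $b_\alpha,V_\alpha,U_\alpha,Z_\alpha,Y_\alpha$. The $i$-th tower and the approximate solution are
$$T_i=\sum_jU_{ij}\lesssim D_i,\qquad\bar u=\sum_iT_i .$$
These series converge locally uniformly on $M\setminus\Sigma$, uniformly in the parameters. The neck radii are $\rho_{ij}=(s_{ij}s_{i,j+1})^{1/2}$. We often drop the index $i$ when it is fixed. The set where no bubble dominates and the set where the $i$-th tower dominates are
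$$\RR=\{\bar u-U_\alpha\geq\delta U_\alpha\text{ for all }\alpha\},\qquad\TT_i=\{\bar u-T_i\leq\tfrac\delta2T_i\}.$$

\begin{lem}\label{rest}
For every $\alpha=(i,j)$,
$$G(\one_{\RR\cap\TT_i}\bar u^p)\leq\delta^2(T_i-U_\alpha),\qquad G(\one_{\RR\setminus\TT_i}\bar u^p)\leq\delta^2(\bar u-T_i).$$
In particular $G(\one_\RR\bar u^p)\leq\delta^2(\bar u-U_\alpha)$.
\end{lem}

\begin{proof}
On $\RR\cap\TT_i$ we have $T_i-U_{il}\geq\frac\delta4U_{il}$ for all $l$. On the other hand, with $\rho_0=\infty$,
$$(T_i-U_{il})/U_{il}\lesssim\sigma^a+(\rho_l/d_i)^{2a}+(d_i/\rho_{l-1})^{2a}\quad\text{for }\rho_l\leq d_i\leq\rho_{l-1}.$$
So $\RR\cap\TT_i$ is covered by the annuli $\{\rho_l/C_\delta\leq d_i\leq C_\delta\rho_l\}$, $l\geq1$, and $\bar u\leq C_\delta s_l^{-a}$ on its part in the $l$-th annulus. That part contributes to the potential at most
$$C_\delta s_l^{-a-4}\rho_l^n(\rho_l+d_i)^{-2a}=C_\delta\varrho_l^2s_{l+1}^a(\rho_l+d_i)^{-2a}\leq C_\delta\sigma^2\min\{b_{il},b_{i,l+1}\}.$$
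Since $\sum_l\min\{U_{il},U_{i,l+1}\}\leq2(T_i-U_\alpha)$, the first inequality holds with $C_\delta\sigma^2$ in place of $\delta^2$. Applied to the towers $k\neq i$, this bounds the contribution of the sets $\RR\cap\TT_k$ by $C_\delta\sigma^2(\bar u-T_i)$.

Outside $\bigcup_k\TT_k$ we have $\bar u\leq C_\delta(\bar u-T_k)$ for every $k$, and hence $\bar u^p\leq C_\delta S^{p-1}(\bar u-T_i)$. The function $\bar u-T_i$ is the potential of a positive measure. By \eqref{3G} and a), this region contributes at most $C_\delta\eta(\bar u-T_i)$.
\end{proof}

The interaction of two bubbles is $\ve_{\alpha\beta}=\int U_\alpha V_\beta^p=\ve_{\beta\alpha}$. For fixed $i$ we set
$$\tau_0=\sum_{k\preceq i}\sum_l\ve_{(i,1),(k,l)},\qquad\tau_j=\ve_{(i,j),(i,j+1)}\quad(j\geq1).$$

\begin{lem}\label{inter}
We have $\tau_0\approx s_1^a\sum_{k\preceq i}T_k(x_i)\lesssim\eta$, and $\tau_j\approx\varrho_j^a$ for $j\geq1$. For $\alpha=(i,j)$ we have $\sum_{\beta\neq\alpha}\ve_{\alpha\beta}\lesssim\tau_{j-1}+\tau_j$ and
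$$\sum_{\beta\neq\alpha}\int Z_\alpha V_\beta^p=\tau_{j-1}\mm(\zeta_j)-\tau_j(a,0)+O(\delta(\tau_{j-1}+\tau_j)).$$
\end{lem}

\begin{proof}
Let $\beta=(k,l)$, where either $k\preceq i$, or $k=i$ and $l<j$. Then $s_\beta+d(x_i,x_k)\geq s_\alpha/\sigma$. So $b_\beta\approx b_\beta(x_i)$ on $B(x_i,s_\alpha/\delta)$, and $b_\beta(x_i)^{p-1}\leq(\sigma/s_\alpha)^4$. Using $U_\alpha\lesssim s_\alpha^aG(x_i,\cdot)$ for the upper bounds, we get
$$\ve_{\alpha\beta}\approx s_\alpha^ab_\beta(x_i),\qquad\int_{B(x_i,s_\alpha/\delta)}U_\alpha V_\beta^p\lesssim(\sigma/\delta)^4\ve_{\alpha\beta}.$$
With b), this gives the sizes of the $\tau_j$. With \eqref{ZU}, it gives $\int Z_\alpha V_\beta^p=\ve_{\alpha\beta}(\mm+O(\delta))$.

For $\beta=(i,j+1)$, the integral of $U_\alpha V_\beta^p$ outside $B(x_i,\delta s_\alpha)$ is $\lesssim(\sigma/\delta)^4\tau_j$. So \eqref{ZU} gives $\int Z_\alpha V_\beta^p=\tau_j(-(a,0)+O(\delta))$.

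All other interactions are negligible. The non-adjacent bubbles of the same tower contribute $O(\sigma^a(\tau_{j-1}+\tau_j))$. For $j\geq2$ the towers $k\preceq i$ contribute $O((s_j/s_1)^a\tau_0)=O(\eta\tau_{j-1})$. By c), the towers $k\succ i$ contribute $O(\lambda_i^{4a})=O(\eta\tau_j)$.
\end{proof}

\section{Fixed point arguments}\label{sec-fixed}

\subsection{The projected problem}

Fix a continuous $\theta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$\chi_\alpha=\theta\Big(\frac{\bar u-U_\alpha}{\delta U_\alpha}\Big),\qquad\chi_0=1-\sum_\alpha\chi_\alpha,\qquad\bar E=p\,3^p\,\bar u^{p-1}\inf_\alpha(\bar u-U_\alpha).$$
The sets $\{\chi_\alpha>0\}$ are disjoint, $0\leq\chi_0\leq\one_\RR$, and $\bar E>0$. Given parameters as in \eqref{par} and $w\in L^1(M)$ with $0\leq w\leq1$, let $E=w\bar E$. Since $\chi_\alpha E\lesssim\delta b_\alpha^p$, Proposition \ref{one} (with $C\delta$ for $\delta$) applies to each bubble. It defines
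$$u_\alpha=u[\chi_\alpha E],\qquad c_\alpha=c[\chi_\alpha E],\qquad u_0=G(\chi_0E),\qquad u=u_0+\sum_\alpha u_\alpha .$$
By that proposition and Lemma \ref{rest},
\begin{equation}\label{apriori}
u_\alpha=U_\alpha(1+O(\delta)),\qquad0\leq u_0\leq\delta(\bar u-U_\alpha)\quad\text{for all }\alpha .
\end{equation}
Therefore $E':=u^p-\sum u_\alpha^p$ satisfies $0\leq E'\leq\inf_\alpha pu^{p-1}(u-u_\alpha)\leq\bar E$.

By b) and c) we can choose distinct points $y_i\notin\Sigma$, independent of the parameters, such that $\lambda_i<d_i(y_i)<2\lambda_i$ and $\sum_{k\neq i}D_k(y_i)\lesssim\eta\lambda_i^{-a}$. There is $c_*>0$, depending only on $(M,g)$, such that $u(y_i)\geq3c_*\lambda_i^{-a}$ if $s_{i1}=\lambda_i$. If $s_{i1}=\kappa\lambda_i$, then $u(y_i)\lesssim(\kappa^a+\eta)\lambda_i^{-a}$, and $\kappa$ is chosen so that this forces $u(y_i)<c_*\lambda_i^{-a}$. We fix any numbers
$$t_i\in I_i:=[c_*\lambda_i^{-a},2c_*\lambda_i^{-a}].$$

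Let $\Pi$ denote the nearest point projection onto the relevant interval or ball in \eqref{par}. Consider the map
\begin{equation}\label{map}
\begin{aligned}
w&\mapsto E'/\bar E,&\qquad s_{i1}&\mapsto\Pi(s_{i1}+t_i-u(y_i)),\\
\varrho_\alpha&\mapsto\Pi(\varrho_\alpha-c_{\alpha,0}),&\zeta_\alpha&\mapsto\Pi(\zeta_\alpha-c_\alpha').
\end{aligned}
\end{equation}
It sends a closed convex subset of the Fr\'echet space $L^1(M)\times\R^{\mathbb N}$ to itself. It is continuous by Proposition \ref{one} and dominated convergence, the majorant being given by \eqref{Lp}.

Its image is relatively compact. Indeed, the parameters range over a compact set, each $u_\alpha$ ranges over a precompact subset of $C^0(M)$, and $u_0$ ranges over a precompact subset of $L^1(M)$. So every sequence of the bounded functions $E'/\bar E$ has a subsequence converging almost everywhere.

By the Schauder--Tychonoff theorem, \eqref{map} has a fixed point, which we consider from now on. By the choice of $I_i$, $s_{i1}$ is not an endpoint of its interval, so $u(y_i)=t_i$. Since $E=E'$, it remains to prove that all $c_\alpha$ vanish.

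\subsection{Balancing}

We fix $i$, and let $\omega$ and $X$ be those of the point $x_i$. Let $\gamma=\min\{1,p-1\}$.

\begin{lem}\label{balance}
For every $j\geq1$,
$$-c_j=\omega(s_j)\big(X(\zeta_j)+O(\delta)\big)+\tau_{j-1}\mm(\zeta_j)-\tau_j(a,0)+O\big(\delta^\gamma(\tau_{j-1}+\tau_j)\big).$$
\end{lem}

\begin{proof}
Let $\alpha=(i,j)$ and $\ve_\alpha=\sum_{\beta\neq\alpha}\ve_{\alpha\beta}$. By \eqref{Gb}, $\int U_\alpha^p(\bar u-U_\alpha)\approx\ve_\alpha$. From $E=E'$ and \eqref{apriori},
$$E=pU_\alpha^{p-1}(\bar u-U_\alpha)(1+O(\delta^\gamma))\quad\text{on }\{\chi_\alpha>0\}.$$
On $\{\chi_\beta>0\}$, $\beta\neq\alpha$, we have $U_\alpha^p\bar u\lesssim\delta^{p-1}U_\alpha U_\beta^p$. Also, by Lemma \ref{rest},
$$\int_\RR U_\alpha^p\bar u\leq\int_\RR U_\alpha\bar u^p=\int V_\alpha^p\,G(\one_\RR\bar u^p)\leq\delta^2\ve_\alpha .$$
Hence $\int(1-\chi_\alpha)U_\alpha^p(\bar u-U_\alpha)\lesssim\delta^\gamma\ve_\alpha$, and \eqref{cf} becomes
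$$-c_\alpha=-c[0]+\sum_{\beta\neq\alpha}\int G(pU_\alpha^{p-1}Z_\alpha)V_\beta^p+O(\delta^\gamma\ve_\alpha).$$
By \eqref{small}, $G(pU_\alpha^{p-1}Z_\alpha)=Z_\alpha+O(\delta U_\alpha)$. We conclude with Proposition \ref{force} and Lemma \ref{inter}.
\end{proof}

Set $\tau_*=\tau_0+\omega(s_1)$. Then
\begin{equation}\label{tau}
(\kappa\lambda_i)^{5a/2}\lesssim\tau_*\lesssim\eta,\qquad\text{and therefore}\qquad\lambda_i^{3a}\ll\tau_*\ll\sigma^a .
\end{equation}
If $M$ is not the round sphere, the lower bound comes from Proposition \ref{force}. On the sphere it comes from d) and Lemma \ref{inter}; this is where iii) is used.

Lemma \ref{balance} compares only consecutive $\tau_j$, and its errors could accumulate along the tower. The Pohozaev identity prevents this.

\begin{lem}\label{poho}
Let $j>n$. If $c_1=\dots=c_j=0$ and $\tau_l\approx\tau_*$ for $1\leq l\leq n$, then $\tau_j\approx\tau_*$, with constants independent of $j$.
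\end{lem}

\begin{proof}
Let $T=T_i$ and $v=\sum_lu_{il}+G(\one_{\TT_i}\chi_0E)$. By Lemma \ref{rest}, $v=T(1+O(\delta))$ and $0\leq u-v\lesssim\bar u-T$. We work with $g_{x_i}$ on the annulus $\{\rho_j/4<|y|<4\rho_n\}$, where all the terms $c_l\cdot Y_l$ of this tower vanish.

On $\TT_i$ the cut-offs of the other towers vanish, so $Pv=u^p-\sum_{k\neq i}\sum_lu_{kl}^p$. Off $\TT_i$ we have $0\leq Pv\lesssim T^p$ and $T\leq\frac2\delta(\bar u-T)$. In both cases
$$|Pv|\lesssim T^p,\qquad|Pv-v^p|\lesssim\delta^{-1}T^{p-1}(\bar u-T).$$
Since $T\lesssim|y|^{-a}$, elliptic estimates bound $\rho^av(\rho\,\cdot)$ in $W^{4,2n}(\{\frac12<|y|<2\})$, uniformly for $\rho_j\leq\rho\leq\rho_n$.

The expression $(\D^2v-v^p)(y\cdot\nabla v+av)$ is a divergence. Its integral over $\{\rho_j<|y|<\rho_n\}$ is, up to sign, $\mathcal P(\rho_n)-\mathcal P(\rho_j)$. Here the Pohozaev flux $\mathcal P(\rho)$ is the integral over the unit sphere of a fixed quadratic form in the $3$-jet of $\rho^av(\rho\,\cdot)$, plus a multiple of the $(p+1)$-th power of that function. Summing the contribution of $P-\D^2$ over dyadic annuli, we obtain
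\begin{align*}
|\mathcal P(\rho_n)-\mathcal P(\rho_j)|&\lesssim\rho_n+\delta^{-1}\int_{|y|<\rho_n}D_i^p(\bar u-T)\\
&\lesssim\rho_n+\delta^{-1}\big((\rho_n/s_1)^a\tau_0+\lambda_i^{4a}\big)\lesssim\delta\tau_* .
\end{align*}
In the last step we used \eqref{tau}, $\rho_n\leq\sigma s_1$, and $\rho_n\leq s_n\lesssim\lambda_i\tau_*^{(n-1)/a}\lesssim\eta\tau_*$.

For $l=n,j$, the function $s_l^av(\rho_l\,\cdot)$ is also bounded in $W^{4,2n}(\{\frac12<|y|<2\})$. By \eqref{UU} it equals
$$A_1+A_2|y|^{-2a}+O(\delta),\qquad A_1=\alpha_n,\quad A_2=\alpha_n(1+|\zeta_{l+1}|^2)^{-a}.$$
By interpolation the error is small in $C^3$ when $\delta$ is small. On radial functions $|y|^{-a}\phi(\log|y|)$ the quadratic form is, with a choice of sign,
$$\phi'\phi'''-\tfrac12\phi''^2-\tfrac12(a^2+\tfrac{n^2}4)\phi'^2+\tfrac{a^2n^2}{8}\phi^2 .$$
For $\phi(t)=A_1e^{at}+A_2e^{-at}$ this equals $4a^2(n-2)A_1A_2\approx1$. Since $(\rho_l/s_l)^{2a}=\varrho_l^a$, and the $(p+1)$-th power is of higher order, we get $\mathcal P(\rho_l)\approx\varrho_l^a\approx\tau_l$. The lemma follows.
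\end{proof}

\begin{prop}\label{zero}
At a fixed point of \eqref{map}, $c_\alpha=0$ for every $\alpha$.
\end{prop}

\begin{proof}
We prove by induction that $c_j=0$ and $C_1^{-1}\tau_*\leq\tau_j\leq C_1\tau_*$, for a suitable $C_1=C_1(M,g)$. Set
$$\tau=\tau_*,\quad\Theta=\omega(s_1)X(\zeta_1)+\tau_0\mm(\zeta_1)\quad\text{if }j=1;\qquad\tau=\tau_{j-1},\quad\Theta=\tau\,\mm(\zeta_j)\quad\text{if }j\geq2 .$$
For $j\geq2$ the induction hypothesis gives $\omega(s_j)\leq\sigma^{1/2}\tau_*\leq\delta\tau$. So in both cases Lemma \ref{balance} reads
\begin{equation}\label{red}
-c_j=\Theta-\tau_j(a,0)+O(\delta^\gamma(\tau+\tau_j)),\qquad\Theta_0\approx\tau,\qquad\lambda_i^{3a}\ll\tau\ll\sigma^a .
\end{equation}

If $\varrho_j=\sigma$, then $\tau_j\gg\tau$ and $c_{j,0}>0$. If $\varrho_j=\lambda_i^3$, then $\tau_j\ll\tau$ and $c_{j,0}<0$. In either case \eqref{map} would move $\varrho_j$. Hence $\varrho_j$ is interior and $c_{j,0}=0$. Then \eqref{red} gives $\tau_j\approx\tau$, with constants independent of $C_1$.

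Suppose that $|\zeta_j|=\Lambda_{x_i}$. The fixed point property then says $-c_j'\in[0,\infty)\zeta_j$. But $\mm'(\zeta_j)$ is a negative multiple of $\zeta_j$, of size $\approx1$. For $j=1$ it follows from this and \eqref{LS} that
$$\dist(\Theta',[0,\infty)\zeta_1)\geq\max\{\omega(s_1)/\Lambda,\ |\mm'|\tau_0-\Lambda\omega(s_1)\}\gtrsim\tau .$$
For $j\geq2$ the distance is $|\mm'|\tau\gtrsim\tau$. This contradicts \eqref{red}. So $\zeta_j$ is interior and $c_j'=0$.

The first $n$ steps give $\tau_l\approx\tau_*$ for $l\leq n$. For $j>n$, Lemma \ref{poho} gives $\tau_j\approx\tau_*$. These constants depend neither on $j$ nor on $C_1$, and we choose $C_1$ larger than all of them.
\end{proof}

\section{Necessary conditions}\label{sec-nec}

In this section $g$ is arbitrary, and constants may depend on the solution. We write $L=-\D+\frac{n-2}{2}J$ for the conformal Laplacian. For $\vp>0$, the curvature $J_\vp$ of $\vp^{2/a}g$ is given by
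$$\JJ(\vp):=-\D\vp-\frac{|\nabla\vp|^2}{a\vp}+aJ\vp=aJ_\vp\,\vp^{\frac n{n-4}}.$$
The operator $\JJ$ is concave and homogeneous of degree one. Evaluating \eqref{Q} at a zero of $J$, we see that for any metric on an open set
\begin{equation}\label{strict}
Q>0\ \text{ and }\ J\geq0\quad\Longrightarrow\quad J>0 .
\end{equation}

\begin{prop}\label{nec}
Let $\Sigma\subsetneq M$ be closed and non-empty. Let $u>0$ be a smooth solution of \eqref{main} on $\Omega=M\setminus\Sigma$ such that $\hat g=u^{2/a}g$ is complete and $\hat J\geq0$. Then i) and ii) of Theorem \ref{thm1} hold.
\end{prop}

\begin{proof}
By \eqref{strict}, $\hat J>0$. Thus $v=u^{\frac{n-2}{n-4}}$ satisfies $Lv>0$.

\step{Step 1} \emph{$v\to\infty$ at $\Sigma$} (compare \cite{MQ}).
If the support of $\vp\in C_c^\infty(\Omega)$ has small $g$-volume, then $\|\vp\|_{L^{2n/(n-2)}}^2\leq C\int\vp L\vp$. This inequality is conformally invariant, so it also holds for $\hat g$ and $\hat L$. The function $w=1/v$ solves $\hat Lw=\frac{n-2}{2}Jw^{\frac{n+2}{n-2}}$, and $w^{\frac{2n}{n-2}}dV_{\hat g}=dV_g$. By completeness, the unit $\hat g$-ball $\hat B$ centered at $y$ leaves every compact subset of $\Omega$ as $y\to\Sigma$. So $\operatorname{vol}_g(\hat B)\to0$. Since $\hat J\geq0$, testing with powers of $w$ times cut-offs controls the whole quadratic form of $\hat L$. Moser's iteration for the critical equation with small energy then gives $w(y)\leq C\operatorname{vol}_g(\hat B)^{\frac{n-2}{2n}}\to0$.

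\step{Step 2} \emph{$\mu:=Pu$ is a positive measure on $M$.}
After a conformal change, $J$ is everywhere positive, everywhere negative, or zero. At a minimum point of $v$ we have $0<Lv\leq\frac{n-2}2Jv$. So $J>0$, and $L$ has a Green function $G_L\approx d^{2-n}$.

The functions $\min\{v,k\}$, extended by $k$, are $L$-superharmonic on $M$. Hence so is $v$, extended by $+\infty$. In particular $v\in L^1(M)$, and $\Sigma$ is polar and has zero volume. It follows that non-negative $L$-superharmonic functions on $\Omega$ extend superharmonically to $M$.

For a regular value $k$ we have $\int_{v=k}|\nabla v|=\int_{v<k}\D v\leq C$. So the flux of $u$ through $\{v=k\}$ is non-negative and $O(k^{-2/(n-2)})$. Since $\JJ(u)>0$, we have $f:=Lu>0$ on $\Omega$, and the sign of the flux gives $f\in L^1$. Green's formula on $\{v<k\}$, with $k\to\infty$, shows that $Lu=f$ on $M$ in the sense of distributions. Thus $u=G_Lf$.

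Write $P=L^2+\operatorname{div}(\mathsf B\nabla\,\cdot)+\mathsf b$ with smooth $\mathsf B$ and $\mathsf b$, and let $f_1=G_L(\operatorname{div}(\mathsf B\nabla u)+\mathsf bu)$. We have $|\nabla G_L|\lesssim d^{1-n}$, and the composition of two kernels $d^{1-n}$ is $O(d^{2-n})$. Hence $|f_1|\leq CG_Lf=Cu$. The integrable function $f+f_1+Cu$ is then non-negative, and
$$L(f+f_1+Cu)=Pu+Cf$$
is positive on $\Omega$. By the extension property, $Pu+Cf$ is a positive measure on $M$. Since $\Sigma$ has zero volume and $Pu=u^p$ on $\Omega$, the claim follows.

\step{Step 3} \emph{There is a smooth $\phi>0$ on $M$ with $P\phi=1$.}
We use an identity of Hang and Yang, valid when the Yamabe constant is positive (\cite[Section 2]{HY1}, \cite[Section 2]{HY2}). There are kernels $\mathcal K=c_nG_L^{(n-4)/(n-2)}$, with $c_n>0$, and $\Gamma\geq0$, both $O(d^{4-n})$, such that $\vp=\mathcal K(P\vp)+\Gamma\vp$ for all smooth $\vp$.

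Smoothing $\mu$, we get $u=\mathcal K\mu+\Gamma u$ almost everywhere. As $\inf\mathcal K\mu>0$, iteration gives $\sum_k\Gamma^k1\leq Cu$. Hence $\Gamma^k\vp\to0$ almost everywhere for every bounded $\vp$. If $P\vp=0$, then $\vp=\Gamma^k\vp$, so $\vp=0$. Thus $P$ is invertible, and $\phi=P^{-1}1=\sum_k\Gamma^k\mathcal K1$ has a positive lower bound.

\step{Step 4} \emph{Condition i).}
By \eqref{Q}, $-\hat\D\hat J+\frac{n^2-4}{2n}\hat J^2\geq0$, which implies $\hat L(\hat J^{\frac n{n+2}})\geq0$. So $v\hat J^{\frac n{n+2}}$ is a positive $L$-superharmonic function. It extends to $M$, and therefore has a positive lower bound. Consequently
$$\JJ(u)=a\hat Jv^{\frac n{n-2}}\geq c\,v^{\frac n{n-2}-\frac{n+2}{n}}=c\,v^{\frac4{n(n-2)}}\to\infty\quad\text{at }\Sigma .$$

We now run the continuity argument of \cite{GM} along $u_t=u+t\phi$, $t\geq0$. By concavity $\JJ(u_t)\geq\JJ(u)+t\JJ(\phi)$, which is positive near $\Sigma$, locally uniformly in $t$. So the set of $t$ for which $\JJ(u_t)>0$ on $\Omega$ is open. It is closed by \eqref{strict}, since $Pu_t>0$, and it contains $0$. Dividing by $t\to\infty$ we find $\JJ(\phi)\geq0$ on the dense set $\Omega$. Thus $\phi^{2/a}g$ satisfies \eqref{H}.

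\step{Step 5} \emph{Condition ii).}
We may now assume \eqref{H}, so that $u=G\mu$. Suppose that a non-zero measure $\nu$ on $\Sigma$ has $\int\WW^\nu d\nu<\infty$. For $\nu$-almost every $y$ we have $\WW^\nu(y)<\infty$ and, by Besicovitch's differentiation theorem, $\mu(B(y,t))/\nu(B(y,t))$ is bounded as $t\to0$. For such a $y\in\Sigma$ we get $\WW^\mu(y)<\infty$.

By Lemma \ref{wolff} ii) and polar coordinates, there is a geodesic segment issuing from $y$ which meets $\Omega$ and along which $u^{1/a}$ is integrable. Follow it from a point of $\Omega$ towards $y$, until it first meets $\Sigma$. This is a divergent curve of finite $\hat g$-length, a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

\noindent\emph{Proof of Theorem \ref{thm2}.}
Let $u$ be the function of Section \ref{sec-fixed}. By Proposition \ref{zero} and $E=E'$,
$$u=G\Big(\sum_\alpha(u_\alpha^p+\chi_\alpha E)+\chi_0E\Big)=G(u^p).$$
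By \eqref{Lp}, $\|u\|_{L^p}<\ve$ if $\eta$ is small. Since $u$ is positive and locally bounded on $M\setminus\Sigma$, it is smooth there. As $u\geq U_\alpha/2$ for all $\alpha$, the measure $\mu=u^pdV_g$ satisfies the assumptions of Proposition \ref{centers} e). So $\WW^\mu=\infty$ on $\Sigma$, and Lemma \ref{wolff} i) gives blow-up and completeness.

Let $\theta_k\in C_c^\infty(M\setminus\Sigma)$ be cut-off functions equal to $1$ on an exhaustion of $M\setminus\Sigma$. The smooth functions $G(\theta_ku^p)$ define metrics of positive scalar curvature by \cite{GM}, and they converge to $u$ in $C^2_{loc}(M\setminus\Sigma)$. So $u^{2/a}g$ has non-negative scalar curvature, which is positive by \eqref{strict}.

Finally, $u(y_i)=t_i$, and the $t_i\in I_i$ were arbitrary. If there are only finitely many centers, then $u$ is locally bounded away from them, so $\Sigma$ is finite. Hence an infinite $\Sigma$ gives infinitely many $y_i$. \hfill$\square$

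\medskip
\noindent\emph{Proof of Theorem \ref{thm1}.}
Sufficiency is Theorem \ref{thm2}, applied to the metric given by i). Conversely, after scaling, a metric as in the statement comes from a solution of \eqref{main}, and Proposition \ref{nec} gives i) and ii). If iii) failed, stereographic projection would give a positive smooth solution of $\D^2u=u^p$ on $\R^n$ defining a complete metric. By Lin's theorem \cite{L} every positive smooth solution is a standard bubble, whose metric is incomplete. \hfill$\square$

\section{Appendix: The total $Q$-curvature near the round metric}

We prove the two sign statements used in Section \ref{sec-force}. By \eqref{Q}, for $\vp>0$ we have $I(\vp)=\mathcal I(\vp^{2/a}g)$, where
\begin{equation}\label{II}
\mathcal I(\tilde g)=\int\Big(\frac a2\,\frac{n^2-4}{2n}J_{\tilde g}^2-a|\Ao_{\tilde g}|^2-\frac1{p+1}\Big)dV_{\tilde g}.
\end{equation}
Let $g_0=\UU^{2/a}dy^2$, which is a round metric on $\mathbb S^n$. Primes denote derivatives at $g_0$. The first lemma is well known, and we include the short proof.

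\begin{lem}\label{second}
The metric $g_0$ is critical for $\mathcal I$. For a smooth symmetric $2$-tensor $k$ on $\mathbb S^n$, the function $f\mapsto\mathcal I''(k+fg_0,k+fg_0)$ has a critical point, and its critical value is at most $-c\|W'(k)\|_{L^2}^2$. Moreover $c\|W'(k)\|_{L^2}\leq\|\Ao'(k)\|_{L^2}$. Here $c=c(n)>0$.
\end{lem}

\begin{proof}
We use the decomposition $k=k_0+\mathcal L_Xg_0+f_0g_0$, with $k_0$ transverse and traceless, and the variation formulas of \cite[Chapters 1 and 4]{Be}. Normalized to the unit sphere, these give $R'(k_0)=0$ and
$$\Ao'(k_0)=\frac{\nabla^*\nabla k_0+2k_0}{2(n-2)},$$
which is again transverse and traceless. They also show that the total scalar curvature has non-positive second variation along the volume preserving path $g_0\exp(\ve k_0)$. Hence, by \eqref{II},
$$\mathcal I'(k_0)=0,\qquad\mathcal I''(k_0,k_0)\leq-2a\|\Ao'(k_0)\|_{L^2}^2\leq-c\|k_0\|_{H^2}^2 .$$
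The metric $g_0$ is also critical in conformal directions, since $\D^2\UU=\UU^p$, and $\mathcal I$ is invariant under diffeomorphisms. So $g_0$ is critical, and Lie derivatives lie in the kernel of $\mathcal I''$. As $Q'(k_0)=0$, we have $\mathcal I''(k_0,fg_0)=0$. Thus $f=-f_0$ is a critical point, with value $\mathcal I''(k_0,k_0)$.

Finally $W'(k)=W'(k_0)$, and $\Ao'(k)-\Ao'(k_0)$ is a trace-free Hessian, hence orthogonal to $\Ao'(k_0)$. Both estimates follow.
\end{proof}

\begin{lem}\label{sign}
Suppose that $\ell(x)\geq a$ and that $M$ is not conformally the round sphere. Then the function \eqref{F} satisfies $F(s,0)\leq-c_x\omega_0$ for $s$ small, with $c_x>0$.
\end{lem}

\begin{proof}
We work with $g_x$, and constants may depend on $x$. Let $\ell'=a$ if $\ell=a$, and $\ell'=a+\frac12$ otherwise. Then $\ell'\leq\ell$, $2\ell'<n-2$ and $s^{2\ell'}=o(\omega_0)$. Since $P$ is positive, $\langle e,\vp\rangle+\frac12\langle P\vp,\vp\rangle\geq-\frac12\langle e,Ge\rangle$. So for every $\vp\in H^2(M)$,
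\begin{equation}\label{test}
F\leq I(V+\vp)-I_0+C\int(V^{p-1}\vp^2+|\vp|^{p+1}).
\end{equation}

\step{Step 1} \emph{The test metric.}
The function $\Psi=\UU^{\frac{n-2}{n-4}}$ solves $-\D\Psi=c_0\Psi^{\frac{n+2}{n-2}}$ on $\R^n$, for some $c_0>0$. The conformal Laplacian $L$ of $g_x$ is positive. Let $\psi>0$ solve $L\psi=c_0\chi\Psi^{\frac{n+2}{n-2}}$ on $M$, and put $\tilde g=\psi^{\frac4{n-2}}g_x$. With $d=d(x,\cdot)$, we have $\psi\approx s^{a+1}(s+d)^{2-n}$ and
$$e_1:=L(\chi\Psi-\psi)=O\big(s^{a+1}(s+d)^{\ell'-n}\big),$$
with the corresponding bound on $\nabla e_1$. The Green representation and Schauder estimates give, on a fixed ball where $\chi=1$,
$$\psi=(1+\beta)\Psi,\qquad1+\beta\approx1,\qquad|\nabla^j\beta|\lesssim(s+|y|)^{\ell'-j}\quad(j\leq2).$$
For $\vp=\psi^{\frac{n-4}{n-2}}-V$ we get $|\vp|\lesssim(s+d)^{\ell'}b$. So \eqref{test} gives $F\leq\mathcal I(\tilde g)-I_0+O(s^{2\ell'})$.

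On that ball $J_{\tilde g}=J_{g_0}(1+\beta)^{-\frac{n+2}{n-2}}$. On its complement $J_{\tilde g}$ is bounded and the $\tilde g$-volume is $O(s^n)$. By \eqref{II}, with the integrals involving $\beta$ taken over the ball,
\begin{align*}
\mathcal I(\tilde g)+a\int|\Ao_{\tilde g}|^2dV_{\tilde g}
&=\int\UU^{p+1}\Big(\frac{(1+\beta)^{-\frac4{n-2}}}{2}-\frac{(1+\beta)^{\frac{2n}{n-2}}}{p+1}\Big)+O(s^n)\\
&=I_0-\int\UU^{p+1}\beta+O(s^{2\ell'}).
\end{align*}
Up to $O(s^n)$, the quantity $c_0\int\UU^{p+1}\beta$ equals
$$\langle L\psi,\psi-\chi\Psi\rangle=\langle e_1,L^{-1}e_1\rangle-\langle e_1,\chi\Psi\rangle\geq-\langle e_1,\chi\Psi\rangle .$$
Furthermore
$$\langle e_1,\chi\Psi\rangle=\langle L(\chi\Psi),\chi\Psi\rangle-\int_{\R^n}|\nabla\Psi|^2+O(s^n)=O(s^{2\ell'}).$$
Indeed, the term linear in $H$ vanishes, because the total scalar curvature is stationary at $g_0$ under volume preserving variations. The remainder is bounded by a multiple of $\int\min\{|y|,1\}^{2\ell}|y|^{-2}\Psi^2$. Altogether
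$$F\leq-a\int|\Ao_{\tilde g}|^2dV_{\tilde g}+o(\omega_0).$$
It remains to show that the integral is $\gtrsim\omega_0$.

\step{Step 2} \emph{The case $\ell>a$.}
As $s\to0$, $s^{-2}\tilde g$ converges in $C^2_{loc}(M\setminus\{x\})$ to a constant multiple $g_\infty$ of $G_L(x,\cdot)^{\frac4{n-2}}g_x$. By scaling and Fatou's lemma,
$$\liminf_{s\to0}s^{-2a}\int|\Ao_{\tilde g}|^2dV_{\tilde g}\geq\int|\Ao_{g_\infty}|^2dV_{g_\infty}.$$
The metric $g_\infty$ is complete, scalar flat and asymptotically flat. If the right-hand side vanished, $g_\infty$ would be Ricci flat, hence Euclidean by the Bishop--Gromov theorem. Then $M$ would be conformally the round sphere, which we have excluded.

\step{Step 3} \emph{The case $\ell=a$.}
Near $x$ we have $\tilde g=g_0\exp k$, where $k=H+\frac4{n-2}\log(1+\beta)\operatorname{Id}$ satisfies $|\nabla^jk|\lesssim(s+|y|)^{a-j}$ for $j\leq2$. In coordinates, $\Ao_{\tilde g}=\Ao'(k)+O((s+|y|)^{2a-2})$. The squared $L^2$ norm of a covariant $2$-tensor, for $g_0$ or for $\tilde g$, is comparable to $\int\UU^2|\cdot|^2dy$. So the remainder has squared norm $O(s^{2a})$. Cutting off $k$ at a small fixed radius $r$ also costs $O(s^{2a})$. Since $W'(k)=W'(h)+O(|y|^{a-1})$, Lemma \ref{second} yields
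$$\int|\Ao_{\tilde g}|^2dV_{\tilde g}\geq c\int_{|y|<r/2}\UU^2|W'(h)|^2dy-Cs^{2a}\gtrsim s^{2a}\log\frac1s .$$
The last step holds because $W'(h)$ is a non-zero homogeneous polynomial of degree $a-2$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AH} D. R. Adams and L. I. Hedberg, \emph{Function spaces and potential theory}, Springer, 1996.

\bibitem{ACD} J. H. Andrade, R. Caju, J. M. do \'O, J. Ratzkin and A. Silva Santos, Constant $Q$-curvature metrics with Delaunay ends: the nondegenerate case, arXiv:2110.05234.

\bibitem{AWY} J. H. Andrade, J. Wei and Z. Ye, Complete metrics with constant fractional higher order $Q$-curvature on the punctured sphere, arXiv:2307.03700.

\bibitem{Be} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Br} S. Brendle, Blow-up phenomena for the Yamabe equation, \emph{J. Amer. Math. Soc.} 21 (2008).

\bibitem{CD} H. Chan and A. DelaTorre, An analytic construction of singular solutions related to a critical Yamabe problem, arXiv:1912.10352.

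\bibitem{CHY} S.-Y. A. Chang, F. Hang and P. C. Yang, On a class of locally conformally flat manifolds, \emph{Int. Math. Res. Not.} (2004).

\bibitem{CM} H. Chen and L. Ma, Complete conformal metrics of constant positive scalar curvature with prescribed isolated singularities, arXiv:2610.31058.

\bibitem{GM} M. J. Gursky and A. Malchiodi, A strong maximum principle for the Paneitz operator and a non-local flow for the $Q$-curvature, \emph{J. Eur. Math. Soc.} 17 (2015).

\bibitem{HJ} Z.-C. Han, Q. Jiang, H.-Y. Wang, J. Xiong and L. Zhang, Isolated singularities of solutions to the Yamabe equation in higher dimensions II, arXiv:2610.24703.

\bibitem{HY1} F. Hang and P. C. Yang, Sign of Green's function of Paneitz operators and the $Q$ curvature, \emph{Int. Math. Res. Not.} (2015).

\bibitem{HY2} F. Hang and P. C. Yang, $Q$-curvature on a class of manifolds with dimension at least 5, \emph{Comm. Pure Appl. Math.} 69 (2016).

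\bibitem{HS} A. Hyder and Y. Sire, Singular solutions for the constant $Q$-curvature problem, arXiv:1911.11891.

\bibitem{K} A. Karakhanyan, Singular Yamabe problem for scalar flat metrics on the sphere, arXiv:1711.01669.

\bibitem{LZ} W. Li and H. Zhang, Singular Yamabe metrics on complements of closed sets, arXiv:2610.21963.

\bibitem{L} C.-S. Lin, A classification of solutions of a conformally invariant fourth order equation in $\R^n$, \emph{Comment. Math. Helv.} 73 (1998).

\bibitem{MQ} S. Ma and J. Qing, Linear potentials and applications in conformal geometry, arXiv:2209.02823.

\bibitem{MP} R. Mazzeo and F. Pacard, A construction of singular solutions for a semilinear elliptic equation using asymptotic analysis, \emph{J. Differential Geom.} 44 (1996).

\bibitem{Mi} J. Milnor, \emph{Singular points of complex hypersurfaces}, Princeton University Press, 1968.

\bibitem{S} R. Schoen, The existence of weak solutions with prescribed singular behavior for a conformally invariant scalar equation, \emph{Comm. Pure Appl. Math.} 41 (1988).

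\bibitem{SY} R. Schoen and S.-T. Yau, Conformally flat manifolds, Kleinian groups and scalar curvature, \emph{Invent. Math.} 92 (1988).

\end{thebibliography}

\end{document}
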